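\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\fg}{\mathfrak g}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\cs}{cs}

\begin{document}
\title[Scalar-flat K\"ahler ends]
{Scalar-flat K\"ahler metrics with quadratic curvature decay on non-compact $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Donaldson's generalized Taub-NUT metrics~\cite{d2}, and the toric metrics that Abreu and Sena-Dias~\cite{as} modelled on them, are scalar-flat K\"ahler metrics with a new kind of geometry at infinity. We prove that the same models govern scalar-flat K\"ahler surfaces with no symmetry. Consider an end with quadratic curvature decay and finite fundamental group, foliated with scale-invariant bounds by hypersurfaces whose diameter grows at most linearly. We show that it has finite energy, and that its universal cover is asymptotic at a polynomial rate either to Euclidean space or to a generalized Taub-NUT metric. We also show that every complete generalized Taub-NUT metric which is not Ricci-flat is the asymptotic model of a one parameter family of complete non-toric scalar-flat K\"ahler metrics on $\R^4$.
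\end{abstract}

\maketitle

\section{Introduction}

Complete scalar-flat K\"ahler surfaces appear when a degenerating sequence of constant scalar curvature K\"ahler metrics is rescaled at points of largest curvature. To use them in a compactness argument one needs to know their geometry at infinity. This has been studied under three kinds of extra hypothesis.
\begin{itemize}
\item[-] \emph{Non-collapsing.} Tian and Viaclovsky~\cite{tv} prove that the ends are asymptotically locally Euclidean (ALE) if the curvature is in $L^2$, the Sobolev inequality holds and $b_1$ is finite. Many such metrics are constructed in~\cite{cs,hv}.
\item[-] \emph{Vanishing Ricci curvature.} Following work of Minerbe~\cite{m} and Chen and Chen~\cite{cc}, Sun and Zhang~\cite{sz} classify the ends of hyperk\"ahler $4$-manifolds of finite energy. Li and Zhang~\cite{lz} have recently shown that every complete Ricci-flat $4$-manifold with quadratic curvature decay has a flat asymptotic cone.
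\item[-] \emph{Symmetry.} Using Joyce's construction~\cite{j,d1}, Donaldson~\cite{d2} deforms the Taub-NUT metric through toric scalar-flat K\"ahler metrics. These have cubic volume growth and exactly quadratic curvature decay~\cite{w1}. Abreu and Sena-Dias~\cite{as} construct metrics asymptotic to them on all strictly unbounded toric $4$-manifolds. Sena-Dias~\cite{sd} and Weber~\cite{w2} prove uniqueness among toric metrics, and Weber~\cite{w3} obtains partial results assuming one Killing field.
\end{itemize}
In this paper we make none of these assumptions. We work with the following class of ends.

\begin{defn}
A \emph{regular end} is a Riemannian manifold $(E,g)$ with a proper smooth function $s:E\to[1,\infty)$, with connected level sets $N_t=\{s=t\}$ and $\p E=N_1$, such that for some constant $C$
\begin{equation}\label{reg}
|\Rm|\le Cs^{-2},\quad C^{-1}\le|\nabla s|\le C,\quad |\nabla^2s|\le Cs^{-1},\quad \diam N_t\le Ct.
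\end{equation}
The diameter is intrinsic. A tensor is said to be $O(s^{-\delta})$ if, for every $l\geq 0$, its $l$-th covariant derivative is bounded by a multiple of $s^{-\delta-l}$.
\end{defn}

To describe the models, let $\alpha\beta<0$ and define on the half-plane $\{(H,r):r>0\}$
\begin{gather*}
\rho=\sqrt{H^2+r^2},\qquad V_{\alpha,\beta}=\frac{1+\alpha(\rho+H)-\beta(\rho-H)}{2\rho},\\
\xi_1=\tfrac12\log(\rho+H)+\alpha H,\qquad \xi_2=\tfrac12\log(\rho-H)+\beta H.
\end{gather*}
With angles $\theta_1,\theta_2$ of period $2\pi$, the \emph{generalized Taub-NUT metric} is
\[
g_{\alpha,\beta}=|V_{\alpha,\beta}|(dH^2+dr^2)+\frac{r^2}{|V_{\alpha,\beta}|}\,\bigl|\nabla\xi_2\,d\theta_1-\nabla\xi_1\,d\theta_2\bigr|^2 ,
\]
where the gradients are Euclidean. It is Ricci-flat iff $\alpha+\beta=0$. For $\alpha>0$ it is Donaldson's complete metric on $\R^4$. For $\alpha<0$ it is defined outside a compact subset of $\R^4$. This sign has to be allowed, because it occurs on the end of the Atiyah-Hitchin manifold.

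Our main result is the following.

\begin{thm}\label{main}
Let $(E,g,\omega)$ be a regular end of a scalar-flat K\"ahler surface, with finite fundamental group. Then $\int_E|\Rm|^2<\infty$ and one of the following holds.
\begin{itemize}
\item[(i)] $E$ is ALE.
\item[(ii)] There are $\alpha\beta<0$, $\delta>0$ and a diffeomorphism $\Phi$, from a neighborhood of infinity in $\R^4$ onto a neighborhood of infinity in the universal cover of $E$, such that
\[
\Phi^*g-g_{\alpha,\beta}=O(\rho^{-\delta})\quad\text{and}\quad\Phi^*\omega-\omega_{\alpha,\beta}=O(\rho^{-\delta}).
\]
\end{itemize}
\end{thm}

Thus the two asymptotic types found in~\cite{as} account for all such ends. One might then expect the global uniqueness theorems of~\cite{sd,w2} to hold without symmetry. On $\R^4$ this is true exactly in the Ricci-flat case.

\begin{thm}\label{R4}
\begin{itemize}
\item[(a)] A complete scalar-flat K\"ahler metric on $\R^4$ with a regular end is either flat or asymptotic to some $g_{\alpha,\beta}$. In the second case
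\[
\int|\Ric|^2=8\pi^2\,\frac{(\alpha+\beta)^2}{|\alpha\beta|},
\]
and if $\alpha+\beta=0$ the metric is Taub-NUT.
\item[(b)] If $\alpha>0>\beta$ and $\alpha+\beta\neq0$, there is a one parameter family of pairwise non-homothetic complete scalar-flat K\"ahler metrics on $\R^4$ which are asymptotic to $g_{\alpha,\beta}$ and are not toric.
\end{itemize}
\end{thm}

\begin{rem}
Curvature decay alone is not enough in Theorem~\ref{main}. The cyclic covers of LeBrun's anti-self-dual blown-up Hopf surfaces~\cite{l2} have scalar-flat K\"ahler ends with quadratic curvature decay and infinite topology. We do not know whether the diameter bound in~\eqref{reg} follows from the other conditions. Ends with infinite fundamental group, such as ALG and ALH ends, are not treated here.
\end{rem}

\begin{rem}
We study rescaled limits on local covers and then average over the collapsed orbits, as Sun and Zhang do in~\cite{sz}. The observation that two isotropy generators become parallel in a limit is due to Li and Sun~\cite{ls}, and a stopping argument related to that of Lemma~\ref{samek} is used in~\cite{lz}. The new difficulties are that there is no volume comparison and that the limits are not flat. The main step is a Liouville theorem for the $SU(\infty)$ Toda equation, Proposition~\ref{toda}. Its proof uses the sliding method of Berestycki and Nirenberg~\cite{bn}.
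\end{rem}

The plan of the paper is as follows. Section~\ref{sec:ends} defines the blow-downs of a regular end. Section~\ref{sec:joyce} recalls the local form of a scalar-flat K\"ahler metric with one or two Killing fields. In Section~\ref{sec:class} we classify the blow-downs, and in Section~\ref{sec:asymp} we obtain the rate of convergence and finish the proof of Theorem~\ref{main}. The two parts of Theorem~\ref{R4} are proved in Sections~\ref{sec:R4} and~\ref{sec:ex}.

\section{Regular ends and their blow-downs}\label{sec:ends}

In this section we describe the limits of a regular end under rescaling. The universal cover of $E$ is again regular, so we assume from now on that $E$ is simply connected. We write $f\approx f'$ when $f/f'$ is bounded above and below by positive constants.

\subsection{Collapse}
The Ricci form $\psi$ of a scalar-flat K\"ahler surface is closed and anti-self-dual, hence harmonic. In harmonic coordinates on local covers, $(g,\psi)$ therefore solves an elliptic system, and $\Rm=O(s^{-2})$ with all derivatives. After mollifying $s$ we may also assume $\nabla s=O(1)$. The flow of $\nabla s/|\nabla s|^2$ identifies $E$ with $N\times[1,\infty)$.

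We use the theory of collapse with bounded curvature in the following form.

\begin{thm}[Fukaya, Cheeger-Fukaya-Gromov, Rong, \cite{f,cfg,r}]\label{cfg}
Let $g_i$ be metrics on a closed simply connected $3$-manifold $N$, with volume tending to zero and with uniform bounds on the diameter, the curvature and each of its derivatives. After passing to a subsequence, there are $k\geq1$ and effective actions of $\T^k$ on $N$ without fixed points, preserving metrics $g_i'$, such that:
\begin{itemize}
\item[(a)] $g_i'-g_i\to0$ in every $C^l$ norm.
\item[(b)] The orbits in the oriented frame bundle $F_i$ of $g_i'$ have intrinsic diameter at most $\ep_i\to0$, and $F_i/\T^k$ converges smoothly and $SO(3)$-equivariantly to a closed manifold.
\end{itemize}
Two such sequences of actions are conjugate for large $i$, up to automorphisms of $\T^k$, by diffeomorphisms tending to the identity in every $C^l$ norm.
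\end{thm}

The last assertion is the compatibility of local structures established in~\cite{cfg}; see also~\cite{prt}. In this situation $N=S^3$, $k\le2$ and the actions are conjugate to linear ones.

For a tensor $P$, let $\bar P$ be its average over the torus and put $P^\perp=P-\bar P$. The components of $\nabla^lP^\perp$ are functions on $F_i$ with mean zero on every orbit. Hence
\begin{equation}\label{poinc}
\|P^\perp\|_{C^l}\le C_l\,\ep_i\,\|P^\perp\|_{C^{l+1}}.
\end{equation}

\subsection{Blow-downs}\label{ssec:bd}
Let $v(t)=t^{-3}\vol N_t$. Given $R_i\to\infty$, replace $(g,\omega,s)$ by $(R_i^{-2}g,R_i^{-2}\omega,s/R_i)$ and pass to a subsequence. If $v(R_i)$ is bounded below, we get a smooth limit on $Y=N\times(0,\infty)$, and we set $k=0$.

If $v(R_i)\to0$, apply Theorem~\ref{cfg} to $N_{R_i}$ and extend the actions to the product. By~\eqref{poinc}, the metric and the K\"ahler form differ from their averages by $o(1)$ on each annulus. We norm the Lie algebra of $\T^k$ by the maximal length on $\{s=1\}$. Pulled back by exponential maps, the metrics converge to scalar-flat K\"ahler metrics. The Lie algebras converge to a $k$-dimensional abelian algebra $\fg$ of holomorphic Killing fields, the same for all these local limits. The local quotients by $\fg$ fit together to form the Gromov-Hausdorff limit $Y=\Sigma\times(0,\infty)$. By (b), the isotropy types pass to the limit, and there are two cases.
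\begin{itemize}
\item[($k=1$)] $\Sigma$ is a sphere with cone points of coprime orders $p,q\ge1$, and $\fg$ is spanned by a field $K$ without zeros. It is the limit of generators $K_i$ with periods $T_i\to0$.
\item[($k=2$)] $\Sigma$ is an interval, and $\fg$ has rank two over its interior. The lattice generators $e_1,e_2$ which vanish on the two singular circles converge to non-zero elements $\nu_1,\nu_2\in\fg$. These vanish over the two edges of $Y$, and we choose signs so that they rotate the normal lines with speed $+1$. The covolume of the lattice tends to zero, so $\nu_2=\la\nu_1$ for some $\la\ne0$.
\end{itemize}
We call $Y$, together with the local limits over it, a \emph{blow-down}. It satisfies~\eqref{reg} for $0<s<\infty$. We write $\Sigma_t=\{s=t\}\subset Y$ and call the end $s\to0$ the \emph{tip}. A rescaling of a blow-down is a blow-down.

\begin{lemma}\label{compact}
Every sequence of blow-downs $Y_j$ has a subsequence which converges, smoothly on local covers, to a blow-down $Y$. Limits of elements of $\fg_j$ belong to $\fg$. In particular $k$ cannot decrease in the limit, and if it does not increase then the quotients $Y_j$ converge smoothly.
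\end{lemma}
\begin{proof}
Take $Y$ along a diagonal sequence of radii. Along this sequence we have the old actions, which define the $Y_j$, and the new ones, which define $Y$. Let $X$ be a limit of normalized generators of the old actions. Estimate~\eqref{poinc} for the old actions shows that $X$ annihilates the functions pulled back from $Y$. The same estimate for the new actions shows that $X$ commutes with $\fg$. So $X$ is a combination of elements of $\fg$ with invariant coefficients, and these are constant because $X$ is Killing.
\end{proof}

\section{The constructions of Joyce and LeBrun}\label{sec:joyce}

In this section we collect the local formulas that we need and introduce the model blow-downs.

\subsection{Two Killing fields}
Let $\fg$ be spanned by commuting holomorphic Killing fields $K,L$ with $\omega(K,L)=0$. Let $G$ be their Gram matrix and $x$ the moment map. We use Donaldson's form~\cite{d1} of Joyce's construction, as in~\cite{as}. The $\fg$-valued form $G^{-1}dx$ is closed, and we write it as $d\xi$ with $\xi=\eta K+\sigma L$. On the quotient surface the function $r=\sqrt{\det G}$ is harmonic, and $d(r*d\xi)=0$. Near an edge with isotropy generator $\nu$, the function $\xi-\nu\log r$ is smooth.

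Let $H+ir$ be holomorphic. Where it is a coordinate, $\eta$ and $\sigma$ are axisymmetric harmonic functions on $\R^3$, and
\begin{equation}\label{joyce}
g=|V|(dH^2+dr^2)+\frac{r^2}{|V|}\bigl|\nabla\sigma\,d\theta_K-\nabla\eta\,d\theta_L\bigr|^2,\qquad V=r(\eta_H\sigma_r-\eta_r\sigma_H)\neq0.
\end{equation}
The K\"ahler form is $dx_K\wedge d\theta_K+dx_L\wedge d\theta_L$, where, up to the sign of $V$,
\begin{equation}\label{mom}
dx_K=r(\sigma_rdH-\sigma_Hdr),\qquad dx_L=-r(\eta_rdH-\eta_Hdr).
\end{equation}

\subsection{One Killing field}
Let $K$ be a holomorphic Killing field without zeros, $z$ its moment map and $W=|K|^{-2}$. By LeBrun~\cite{l1},
\[
g=Wh+W^{-1}\theta^2,\qquad h=dz^2+e^u|d\zeta|^2,\qquad \omega=dz\wedge\theta+We^u\,dx\wedge dy .
\]
Here $\zeta=x+iy$ is a local coordinate, constant along the $h$-gradient $\p_z$ of $z$, and $u$ solves the Toda equation
\begin{equation}\label{todaeq}
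u_{xx}+u_{yy}+(e^u)_{zz}=0.
\end{equation}
In particular the flow of $\p_z$ maps level sets of $z$ conformally to level sets. The function $u_z$ does not depend on the choice of $\zeta$. A function $f$ is a \emph{monopole} if the form $F_f=*_h(df+fu_zdz)$ is closed, that is, if
\[
\mathcal Mf:=f_{xx}+f_{yy}+(fe^u)_{zz}=0 .
\]
This is the linearization of~\eqref{todaeq}. The function $W$ is a monopole and $d\theta=F_W$. The scaling symmetry of~\eqref{todaeq} gives another monopole,
\[
B=2-zu_z .
\]
The quotient of a monopole by a positive monopole solves an elliptic equation with no term of order zero. On $\Sigma\times(0,\infty)$ we call $\int_\Sigma F_f$ the \emph{flux} of $f$.

For the metric~\eqref{joyce} we have $z=x_K$ and, as in Ward~\cite{wa},
\begin{equation}\label{ward}
h=dz^2+r^2(d\sigma^2+d\theta_L^2),\qquad W=\frac{|V|}{r^2|\nabla\sigma|^2}.
\end{equation}
So $(h,z)$ depends only on $\sigma$, and each harmonic $\eta$ gives a monopole $V/(r^2|\nabla\sigma|^2)$.

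\subsection{The models}
For $\la\neq0$ set
\[
\sigma_\la=\tfrac12\log(\rho-H)+\tfrac\la2\log(\rho+H),\qquad V_\la=\frac{(\rho+H)+\la(\rho-H)}{2\rho}.
\]
For $\la>0$ let $M_\la$ be the metric~\eqref{joyce} with $\eta=H$ and $\sigma=\sigma_\la$, over the closed half-plane minus the origin. It has $V=V_\la$, $\nu_1=L$ and $\nu_2=\la L$. Under dilations of the half-plane, $|K|$ is invariant and $|L|\approx r$ has degree one.

The metric $g_{\alpha,\beta}$ has, for $\la=-\beta/\alpha$, $K=\p_{\theta_1}-\la\p_{\theta_2}$ and $L=\p_{\theta_2}$,
\begin{equation}\label{tn}
\eta=\alpha H+\tfrac12\log(\rho+H),\qquad\sigma=\sigma_\la,\qquad V=\alpha V_\la+\frac1{2\rho}.
\end{equation}

\begin{lemma}\label{pert}
The end of $g_{\alpha,\beta}$ is regular, with $s=\rho$. If axisymmetric functions which are $O(\rho^{-1})$ on $\R^3$ are added to $\xi_1$ and $\xi_2$, then the metric and the $2$-form given by~\eqref{joyce} and~\eqref{mom} change by $O(\rho^{-1})$.
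\end{lemma}
\begin{proof}
Outside a cone about the half-axis $H<0$, use~\eqref{tn} and the coordinates $(H,re^{i\theta_L},\theta_K)$. The coefficients of the metric and the $2$-form depend smoothly on $\nabla\eta$ and $\rho\nabla(\sigma-\log r)$, as long as $|V|$ is bounded below. These two fields are $O(1)$, and they change by $O(\rho^{-1})$. Near $H<0$, exchange the indices $1$ and $2$.
\end{proof}

\section{The classification of the blow-downs}\label{sec:class}

The purpose of this section is to prove the following theorem.

\begin{thm}\label{class}
The energy of $E$ is finite, and all blow-downs of $E$ have the same $k$. If $k=0$, then $E$ is ALE. Otherwise there is $\la>0$ such that every blow-down is $M_\la$. If $k=1$, then $\la=q/p$ and $\fg$ is spanned by the bounded field $K$ of $M_\la$.
\end{thm}

Exchanging the two edges identifies $M_\la$ with $M_{1/\la}$, and we do not distinguish them.

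\subsection{The energy}
Write $\psi=da$ on $E$ and let $\cs(t)=\int_{N_t}a\wedge da$. Since $\psi$ is anti-self-dual,
\begin{equation}\label{csmono}
\cs(t')-\cs(t)=-\int_{t\le s\le t'}|\psi|^2 .
\end{equation}

\begin{lemma}\label{cslemma}
The function $\cs$ has a finite limit $\cs_\infty$, and $\int_E|\Rm|^2<\infty$. If there is a blow-down with $k=2$, then
\[
|\cs_\infty|=4\pi^2(\la-1)^2/|\la|.
\]
If there is one with $k=1$, then $|\cs_\infty|=4\pi^2d^2pq$, where $d$ is the degree over $\Sigma$ of the orbifold line bundle $\langle K,JK\rangle^\perp$. In this case $pq$ is the denominator of $|\cs_\infty|/4\pi^2$.
\end{lemma}
\begin{proof}
We compute $\lim\cs(R_i)$ along a sequence which defines a blow-down. If $k=0$ it is finite, by smooth convergence.

Let $k\geq1$. The integral $\int a\wedge da$ is an invariant quadratic form on the closed $2$-forms of $S^3$, so $\bar\psi$ and $\psi^\perp$ are orthogonal for it. Every element of the torus is the exponential of a field of norm at most $C\ep_i$. The homotopy formula therefore gives $\psi^\perp$ a primitive bounded by $C\ep_i$, and we may replace $\psi$ by $\bar\psi$.

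Suppose $k=2$. Take $a$ invariant and put $a_j=a(e_j)$. These are functions on $\Sigma=[0,1]$ with $a_1(0)=a_2(1)=0$, and
\[
\int a\wedge da=\pm4\pi^2\int_0^1(a_1da_2-a_2da_1).
\]
In the limit $da_j=-\iota_{\nu_j}\psi$. Hence $a_2=\la(a_1-a_1(1))$, and the last integral equals $\la a_1(1)^2$. For a Killing field with moment map $x$, its contraction with $\psi$ is $\pm\frac12d\Delta x$. For $\nu_1$, the value of $\frac12\Delta x$ on an edge is its speed of rotation there, which is $1$ or $1/\la$. So $a_1(1)=\pm(1-1/\la)$.

Suppose $k=1$. Let $\theta_i$ be the connection form with $\theta_i(K_i)=1$, and write $\iota_{K_i}\bar\psi=-df_i$. The form $\psi_i=\bar\psi-d(f_i\theta_i)$ is basic. For a suitable additive constant in $f_i$, it converges to the curvature of $\langle K,JK\rangle^\perp$. Since $f_i\theta_i$ is bounded in $C^1$ and the volume tends to zero, we may replace $\bar\psi$ by $\psi_i$. On $\Sigma$ this form is cohomologous to a multiple of $d\theta_i$, and $\int_\Sigma d\theta_i=\pm T_i/pq$. So the quadratic form takes the value $\pm pq(\int_\Sigma\psi_i)^2$ on it, which tends to $\pm4\pi^2d^2pq$. The isotropy groups act faithfully on the line bundle, so $dpq$ is an integer prime to $pq$. This gives the claim about the denominator.

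By~\eqref{csmono}, $\cs$ is monotone. It therefore converges, and $\psi\in L^2$. The Gauss-Bonnet integrand is a multiple of $|\mathcal W^-|^2-|\psi|^2$, where $\mathcal W^-$ is the Weyl tensor. The boundary terms on $N_t$ are bounded by~\eqref{reg}. Hence $\mathcal W^-\in L^2$.
\end{proof}

\begin{lemma}\label{ale}
If some blow-down has $k=0$, then all of them do and $E$ is ALE.
\end{lemma}
\begin{proof}
Such a blow-down $Y$ is flat, since the energy is finite. Normalize its developing map so that the tip goes to $0\in\R^4$. A shortest path to the tip develops to a segment, so the distance to the tip is the norm of the developing map. This map is then a proper local isometry onto $\R^4\setminus\{0\}$, hence an isometry. The hypersurface $\{s=1\}$ encloses a ball of radius $1/C$, so its volume has a definite lower bound. Thus the limit values of the continuous function $v$ omit an interval $(0,c)$, and $v$ is bounded below.

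Now the rescaled $N_t$ have bounded geometry, and the rescaled curvature of $E$ tends to zero. Let $\mathcal E(t)=\int_{s\geq t}|\Rm|^2$. In Uhlenbeck's gauge~\cite{u}, the Chern-Simons integrals over $N_t$ of the canonical bundle and of $TE$ are bounded by $Ct\int_{N_t}|\Rm|^2$. Up to universal factors they equal $\int_{s\geq t}|\psi|^2$ and $\int_{s\ge t}|\mathcal W^-|^2$. The integer ambiguity vanishes because both sides are small. Hence $\mathcal E\le-Ct\mathcal E'$, and $\mathcal E$ decays like a power of $t$. By interpolation $|\Rm|\le Cs^{-2-\delta}$ for some $\delta>0$. An end with this decay and Euclidean volume growth is ALE, by~\cite[Theorem 1.1]{bkn}.
\end{proof}

From now on we assume that no blow-down has $k=0$.

\subsection{Blow-downs with two Killing fields}
By Lemma~\ref{compact}, the next proposition applies to every blow-down with $k=2$.

\begin{prop}\label{toric}
Let $Y=[0,1]\times(0,\infty)$ carry scalar-flat K\"ahler data as in the case $k=2$ of Section~\ref{ssec:bd}, satisfying~\eqref{reg} and $\nu_2=\la\nu_1$. Suppose that every sequence of rescalings of $Y$ subconverges smoothly, after linear changes of $\fg$, to data of the same kind. Then $\la>0$ and $Y$ is $M_\la$.
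\end{prop}
\begin{proof}
Complete $L=\nu_1$ to a basis $K,L$. The constant $\omega(K,L)$ is zero, since $L$ has zeros.

The dyadic annuli of $Y$ have moduli bounded below. So there is a conformal map $\zeta$ from $Y$ onto the closed upper half-plane minus the origin, with the tip at the origin. The bounded harmonic function $\arg\zeta$ is determined by its boundary values, so it passes to limits of rescalings. It follows that $|d\zeta|/|\zeta|\approx1/s$, and that $|L|\approx s$ along each interior ray. It also follows that $r$, $\eta$ and $\sigma$ grow at most polynomially in $|\zeta|^{\pm1}$, apart from the logarithmic singularities of $\sigma$ along the edges.

The harmonic function $r$ is positive and vanishes on the edges. Hence we can take
\[
H+ir=a\zeta-b/\zeta,\qquad a,b\ge0.
\]
Fix one of the two ends of $Y$. There $H+ir$ is a coordinate, which tends to $0$ or to $\infty$. Changing the sign of $H$ if necessary, we assume that the first edge is $H>0$. Then $\eta$ and $f=\sigma-\sigma_\la$ are axisymmetric harmonic functions of polynomial growth on a punctured neighborhood of $0$ or $\infty$ in $\R^3$. Expand them in homogeneous terms. Let $\eta_n$, of degree $n\neq0$, be the dominant non-constant term of $\eta$ at this end.

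Since $|L|\le Cs$, the moment map $x_L$ has a limit at the tip. It is constant on each edge, so the two constants agree. By~\eqref{mom}, $\eta$ has no term in $1/\rho$. Thus $n\neq-1$.

We claim that $f-c\eta$ is bounded at this end for some constant $c$. Adding a multiple of $L$ to $K$ adds a multiple of $\eta$ to $f$. If the claim fails, we can therefore assume that $f$ has an unbounded dominant term $f_m$ with $m\neq n$. Then $d\eta_n\wedge df_m\not\equiv0$, because a harmonic function of a harmonic function is affine. So $\rho|\nabla\eta\wedge\nabla\sigma|/|\nabla\eta|$ is unbounded along a generic ray. But in the quotient metric $|d\eta\wedge d\sigma|=1/r$ and $|d\eta|=|L|/r$. The same quantity is thus comparable to $s/|L|$, which is bounded along the ray. This proves the claim, and we choose $K$ so that $f$ is bounded at this end.

The dominant term of $V$ is now obtained from $\eta_n$ and $\sigma_\la$. It equals
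\[
\frac{1+\la}2\,\p_H\eta_n+\frac{1-\la}2\,\frac{n\,\eta_n}\rho .
\]
If $n\ne1$, then $\p_H\eta_n$ and $\eta_n$ restrict to non-zero spherical harmonics of different positive orders. Their combination is non-zero and has mean zero, so it changes sign. This contradicts $V\neq0$. Hence $n=1$. The dominant term is then a multiple of $V_\la$, which forces $\la>0$.

If $b>0$, then $\rho\to\infty$ at the tip, and by~\eqref{mom} $x_L$ grows there like $r^2$. This is impossible, so $b=0$. Now $\eta$ is harmonic on $\R^3\setminus\{0\}$, and its dominant non-constant term is linear at both ends. So it is affine in $H$. For a suitable $c$ the harmonic function $f-c\eta$ is then bounded on $\R^3\setminus\{0\}$, hence constant. After changing $K$ we have $\eta=H$ and $\sigma=\sigma_\la$, up to constants.
\end{proof}

\begin{lemma}\label{samek}
All blow-downs have the same $k$.
\end{lemma}
\begin{proof}
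Consider the continuous function
\[
m(t)=\frac{\vol N_t}{2t^2\max_{N_t}\inj_{N_t}}.
\]
Along a sequence with $k=2$ we have $m(R_i)\to0$, since the area of a flat torus is at most a constant times the product of its injectivity radius and its diameter. Along a sequence with $k=1$ the shortest loops at regular points are the orbits. So $m(tR_i)$ converges, locally uniformly in $t$, to
\[
m_Y(t)=\frac{\int_{\Sigma_t}|K|\,dA}{t^2\max_{\Sigma_t}|K|}>0.
\]

Suppose that both values of $k$ occur, and let $\ep>0$ be small. Starting from a sequence with $k=2$, increase each radius until $m$ first reaches $\ep$. The new radii define a blow-down $Y_\ep$ with $k=1$. The ratio of the old radii to the new ones tends to zero, because $m_{Y_\ep}>0$. Hence
\begin{equation}\label{stop}
m_{Y_\ep}(t)\le m_{Y_\ep}(1)=\ep\quad\text{for all }t\le1.
\end{equation}
Let $\ep\to0$. By Lemma~\ref{compact} and Proposition~\ref{toric}, the $Y_\ep$ subconverge to some $M_\la$ with $k=2$. Their normalized Killing fields converge to a non-zero $X\in\fg$.

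If $X$ had no zeros, the orbifolds $\Sigma_1\subset Y_\ep$ would have bounded curvature and area tending to zero. But their Euler characteristic is $1/p+1/q$, and $pq$ is fixed by Lemma~\ref{cslemma}. So $X$ is a multiple of $L$. The limit volume density on $M_\la$ is $r$, and $s\approx\rho$ there. Therefore
\[
\frac{m_{Y_\ep}(t)}{m_{Y_\ep}(1)}\longrightarrow\frac1{t^2}\cdot\frac{\int_{\Sigma_t}r}{\int_{\Sigma_1}r}\cdot\frac{\max_{\Sigma_1}|L|}{\max_{\Sigma_t}|L|}\geq\frac ct .
\]
For small $t$ this contradicts~\eqref{stop}.
\end{proof}

\subsection{Blow-downs with one Killing field}

\begin{prop}\label{toda}
Suppose that all blow-downs have $k=1$. Then each of them is $M_{q/p}$, with $K$ the bounded field, and $d=\pm(1/p-1/q)$.
\end{prop}
\begin{proof}
By Lemma~\ref{compact} the blow-downs form a compact family, so their continuous scale-invariant quantities are uniformly bounded. We refer to this as compactness. In particular $|d\log|K||\le C/s$. The function $\ell=s|K|$ therefore satisfies $|d\ell|_h\le C$, and $h$ has bounded geometry at scale $\ell$. Let $\ell_t=\max_{\Sigma_t}\ell$.

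\smallskip
\emph{Step 1: the moment map.}
The flux of $W$ is $\lim(\pm T_i/pq)=0$. For $c\in\R$, the closed form
\[
\varpi_c=\omega-d((z-c)\theta)=We^udx\wedge dy-(z-c)d\theta
\]
descends to $Y$, and is a positive area form on $S_c=\{z=c\}$. Let $I_t=z(\Sigma_t)$, an interval of length at most $C\ell_t$. If $c\in I_t$, then $\varpi_c$ is uniformly bounded on $\Sigma_t$ in the metric $Wh$. Its integral over any part of $\Sigma_t$ is then at most $Ct^2$. The integral $\int_{\Sigma_t}\varpi_c$ is independent of $t$ and $c$, so it vanishes. Thus $\varpi_c$ is exact, and $S_c$ has no compact component.

We claim that $I_t\subset I_{t'}$ for $t<t'$. Suppose that $\max I_{t'}<c<\max I_t$, and apply Stokes' theorem to $\varpi_c$ on $\{z>c,\ \ep<s<t'\}$. The boundary integral over $\Sigma_\ep\cap\{z>c\}$ is at most $C\ep^2$ if $c\in I_\ep$, and is zero otherwise. So the non-empty surface $S_c\cap\{s<t'\}$ has zero area, which is absurd. The same argument applies to the minimum.

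Following the gradient of $z$ from a maximum point on $\Sigma_t$, we now get $\max I_{2t}\ge\max I_t+c\ell_t$. Hence $|I_t|\approx\ell_t$ and $|I_{2t}|\geq(1+c)|I_t|$. So, for some $\mu>0$,
\begin{equation}\label{grow}
\ell_{t'}/\ell_t\ge c\,(t'/t)^\mu\quad\text{for } t\le t'.
\end{equation}
We normalize $z$ to vanish at the tip. Then $|z|\le C\ell$. Summing over dyadic annuli, the $h$-area of $S_c\cap\{\ell\le R\}$ is at most $CR^2$.

\smallskip
\emph{Step 2: global coordinates.}
Along a flow line of $\p_z$ we have $|d\ell/dz|\le C$. The line can only cease to exist by running into the tip, at $z=0$. So the flow identifies all $S_c$ with $c>0$ with one orbifold Riemann surface $S_+$, and $S_0$ with the complement of a compact set $Z_+\subset S_+$. We define $S_-$ and $Z_-$ in the same way.

Let $Q\subset S_1$ be compact and connected, and let $Q_c$ be its image in $S_c$. By the area bound, for large $c$ there is a cut-off function on $S_1$ which equals $1$ on $Q$, vanishes for $\ell\geq c$, and has Dirichlet energy at most $C/\log c$. Its image on $S_c$ has the same energy and is supported where $\ell\approx c$. There $c^{-2}h$ has bounded geometry and area. The components of $S_c$ are non-compact, so $Q_c$ lies within bounded distance of a disc of definite size on which the cut-off vanishes. The length-area method gives $\diam Q_c=o(c)$. So $Q$ lies in a disc with at most one cone point. Each component of $S_\pm$ is therefore simply connected and parabolic. It is a copy of $\C$ with at most one cone point.

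For small $c$, the image of $Z_+$ in $S_c$ lies in $\{\ell\le Cc\}$. A cut-off between $\ell=Cc$ and $\ell=1$ shows that $Z_+$ has capacity zero, and the same holds for $Z_-$. These sets are totally disconnected and do not separate. Since $Y$ is connected, so are $S_\pm$. The conformal map $S_+\setminus Z_+\to S_-\setminus Z_-$ extends across $Z_+$ and fixes infinity, so it is affine. We obtain coordinates $(\zeta,z)$ in which $Y=(\C\times\R)\setminus(Z_+\times\{0\})$. As $Y$ has two ends, $Z_+$ is a single point, which we take to be $0$.

The singular curves of $Y$ are flow lines which join the tip to infinity, so they are half-axes of $\{\zeta=0\}$. Let $p$ be the order along $z>0$, and $q$ the order along $z<0$.

The coordinate $\zeta$ is unique up to a constant factor, and it passes to limits of blow-downs. Indeed, the upper half-axis is the only flow line on which $\ell\le Cz$ for all $z>0$, and this property passes to limits. Koebe's theorem then gives convergence of the normalized univalent functions $\zeta|_{S_1}$. The flow and the maximum principle give convergence on the rest of $Y$. So compactness applies to quantities defined using $\zeta$.

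\smallskip
\emph{Step 3: sliding.}
Write $\zeta=e^{\tau+i\varphi}$ and $U=u+2\tau$. Then
\[
U_{\tau\tau}+U_{\varphi\varphi}+(e^U)_{zz}=0.
\]
The fields $\p_\tau$ and $\p_\varphi$ are smooth on the orbifold $Y$. The functions $A=U_\tau$ and $U_\varphi$ are smooth monopoles. On the two half-axes $A$ equals $2/p$ and $2/q$, and $U_\varphi=0$. By compactness $A$, $U_\varphi$ and $B$ are bounded. We will show that $A\geq c>0$.

We first show that, uniformly over all blow-downs,
\begin{equation}\label{coarse}
v_b:=U(\tau+b,\varphi,z)-U(\tau,\varphi,z)\geq cb-C\quad\text{for }b\geq0.
\end{equation}
Let $\kappa_t=\max_{\Sigma_t}|\zeta|$. It increases with $t$ by the maximum principle, and $\kappa_{2t}\le C\kappa_t$ by compactness. Also by compactness, there is $\ep>0$ such that $A\geq c$ where $|\zeta|\le\ep\kappa_s$. Where $|\zeta|\geq\ep\kappa_s$, the functions $U-2\log\ell$ and $\tau-\log\kappa_s$ are bounded. If both endpoints of a segment $[\tau,\tau+b]$ lie in this second region, then~\eqref{coarse} follows from~\eqref{grow} for large $b$, and from the bound on $A$ for bounded $b$. For a general segment, cut it at its first and last points in the second region.

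Let $b_*$ be the least non-negative number such that $v_b\ge0$ on every blow-down for all $b\geq b_*$. Suppose $b_*>0$. There are then $b_j\to b_*$ and points of blow-downs at which $v_{b_j}<0$. Rescale these points to $s=1$ and pass to a limit. We get a blow-down on which $v=v_{b_*}$ is non-negative and has a zero. The zero is not on the axis, where $v$ equals $2b_*/p$ or $2b_*/q$. Off the axis
\[
v_{\tau\tau}+v_{\varphi\varphi}+(av)_{zz}=0,\qquad a=e^U\,\frac{e^v-1}v>0.
\]
By the strong maximum principle $v\equiv0$, which contradicts its values on the axis. So $b_*=0$ and $A\ge0$. The strong maximum principle gives $A>0$, and compactness gives $A\geq c$.

\smallskip
\emph{Step 4: symmetry.}
Any positive monopole $f$ with zero flux is a multiple of $W$. To see this, note that by Harnack's inequality and the maximum principle, $f/W$ has a limit in $[0,\infty]$ at each end of $Y$. If $f/W$ is not constant, the two limits differ. A regular level set $\{f/W=c\}$ between them is compact and homologous to $\Sigma$. On it $F_{f-cW}=W*_hd(f/W)$, and this form has non-zero integral. But $f-cW$ has zero flux, a contradiction.

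The flux of a bounded monopole is at most $C\ell_t$ for every $t$, so it is zero. We apply the last paragraph to $A$, $U_\varphi+CA$ and $B+CA$. It shows that $A$, $U_\varphi$ and $B$ are multiples of $W$. Since $U_\varphi=0$ on the axis and $B=2$ on $S_0$, we get
\begin{equation}\label{prop}
U_\varphi=0,\qquad B=\gamma A,\qquad W=cA
\end{equation}
for positive constants $\gamma$ and $c$. So $\p_\varphi$ preserves $h$, $z$ and $W$. The field $X=z\p_z+\gamma\p_\tau$ satisfies $\mathcal L_Xh=2h$, $Xz=z$ and $XW=0$.

Write $\iota_{\p_\varphi}d\theta=-df$, with $f$ homogeneous of degree one under $X$. It is constant on each half-axis, so it vanishes there. Let $L_0$ be the sum of $fK$ and the horizontal lift of $\p_\varphi$. This is a holomorphic Killing field which commutes with $K$ and vanishes over both half-axes. We are in the situation of Proposition~\ref{toric}, with $\nu_1=pL_0$, $\nu_2=qL_0$ and with $s$ replaced by $(z^2+e^U)^{1/2}$. Its hypothesis on rescalings holds because $X$ is a homothety. So $Y$ is $M_{q/p}$, and $K$ is bounded by~\eqref{prop}.

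Finally, $\zeta\p_\zeta$ is a section of $\langle K,JK\rangle^\perp$ with simple zeros, in orbifold charts, along the two half-axes. These cross $\Sigma$ with opposite orientations, so $d=\pm(1/p-1/q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}]
It only remains to see that $\la$ does not depend on the blow-down. For both $k=1$ and $k=2$, Lemma~\ref{cslemma} now gives
\begin{equation}\label{csla}
|\cs_\infty|=4\pi^2(\la-1)^2/\la ,
\end{equation}
and this determines $\la$ up to inversion.
\end{proof}

\section{Asymptotic behavior}\label{sec:asymp}

In this section we assume $k\geq1$ and pass from the blow-downs to the end itself. We call a tensor \emph{negligible} if it is $O(s^{-n})$ for every $n$.

\subsection{An approximate symmetry}
The orbits of the torus may collapse more slowly than any power of $s$. For this reason~\eqref{poinc} is not enough, and we also use the equation.

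\begin{prop}\label{sym}
Near infinity there is a $\T^k$-action on $E$, with the same limits as the actions of Section~\ref{ssec:bd}, for which $g^\perp$ and $\omega^\perp$ are negligible.
\end{prop}
\begin{proof}
Since $k$ is the same for all sequences, Theorem~\ref{cfg} gives actions at all large radii $2^j$. By its last assertion, consecutive actions are conjugate by diffeomorphisms tending to the identity. Cutting these off in $s$, we get one action near infinity which preserves $s$. In the scale-invariant norms of $\bar g$, estimate~\eqref{poinc} holds on $\{t\le s\le 2t\}$ with a factor $\ep(t)\to0$.

We next fix a gauge. For a metric $g'$, let $\mathcal B(g')$ be the $g'$-trace of the difference between the connections of $g'$ and $\bar g$. On $\{s\geq R\}$ we solve
\[
\mathcal B(\exp_Z^*g)^\perp=0,\qquad \bar Z=0,\qquad Z|_{s=R}=0,
\]
where $\exp_Z(x)=\exp_x Z(x)$ is defined using $\bar g$, and $Z/s$ is small in the scale-invariant $C^{2,1/2}$ norm. As $R\to\infty$, the error at $Z=0$ tends to zero. The linearization, multiplied by $s^2$, approaches the operator $P=s^2(\Ric-\nabla^*\nabla)$ of $\bar g$, which commutes with averaging. For a large constant $\Lambda_0$ the operator $P-\Lambda_0$ is invertible. On fields with $\bar Z=0$, estimate~\eqref{poinc} absorbs the $C^0$ term in the Schauder estimate for $P-\Lambda$, for all $0\le\Lambda\le\Lambda_0$. So $P$ is uniformly invertible on these fields for large $R$, and the implicit function theorem gives $Z$. Differentiating the equation bounds all its derivatives. By~\eqref{poinc}, $Z/s$ tends to zero at infinity. We replace $(g,\omega)$ by its pull-back, so that $\mathcal B(g)$ is invariant.

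Let $\phi\in\T^k$. The metrics $g$ and $\phi^*g$ have the same $\mathcal B$, and both satisfy $\Delta\Ric=\Rm*\Ric$. In this gauge the Ricci tensor is elliptic in the metric. So the differences $\phi^*g-g$ and $\phi^*\Ric-\Ric$ solve a homogeneous linear elliptic system with bounded coefficients. Fix $l\geq3$, and let $n(t)$ be the scale-invariant $C^l$ norm of $g^\perp$ on $\{s\geq t\}$. Interior estimates bound the $C^{l+1}$ norm of $g^\perp$ on $\{s\geq2t\}$ by $Cn(t)$. Then~\eqref{poinc} gives $n(2t)\le o(1)\,n(t)$, so $g^\perp$ is negligible.

Since $\omega$ is parallel, $\nabla\omega^\perp$ is bounded by $C|\omega^\perp|/s$ plus a negligible term, and similarly for higher derivatives. By~\eqref{poinc}, $\omega^\perp$ is negligible too.
\end{proof}

We now replace $\omega$ by $\bar\omega$, and $g$ by the compatible invariant metric obtained from $\bar g$ by polar decomposition. These changes are negligible, and so are the Nijenhuis tensor and the scalar curvature of the result. The norms of fixed elements of the Lie algebra change by bounded factors from one dyadic annulus to the next. Hence the local identities of Section~\ref{sec:joyce} hold up to negligible errors.

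\subsection{The case $k=2$}
We use the lattice basis $e_1,e_2$. The quotient is conformally a neighborhood of infinity in a half-plane, with coordinate $\zeta$. After rescaling, $\zeta$ converges to the coordinate $H+ir$ of $M_\la$.

The function $\sqrt{\det G}$ vanishes on the edges and has negligible Laplacian. Fix a large $n$. Solving a Poisson equation, we correct this function by $O(s^{-n})$ to a harmonic function $r$ which vanishes on the edges. Then $H+ir$ is meromorphic at $\zeta=\infty$. Comparison with $M_\la$ shows that the pole is simple, so $(H,r)$ are coordinates near infinity. We let $e_1$ vanish on $H>0$. The function
\[
\xi-\tfrac12e_1\log(\rho-H)-\tfrac12e_2\log(\rho+H)
\]
is smooth and axisymmetric outside a ball of $\R^3$. It has polynomial growth, and its Laplacian decays to high order. It therefore equals $\sum_{j\geq0}c_jP_j+O(\rho^{-1})$, where the sum is finite, $P_j$ is the axisymmetric harmonic polynomial of degree $j$, and $P_1=H$.

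Take a blow-down. Let $\rho_i$ be the corresponding scales in the half-plane, and let $\Lambda_i$ be the isomorphisms from the Lie algebra to $\fg$. We have $\Lambda_ie_1\to L$, $\Lambda_ie_2\to\la L$ and $\Lambda_id\xi\to K\,dH+L\,d\sigma_\la$. Hence
\[
\rho_i\Lambda_ic_1\to K,\qquad \rho_i^j\Lambda_ic_j\to0\quad(j\geq2).
\]
The first limit and $\Lambda_ie_1\to L$ give $\|\Lambda_i^{-1}\|\le C\rho_i$. The second then gives $c_j=0$ for $j\geq2$. Write $c_1=\alpha e_2+\beta e_1$. It is non-zero and $\Lambda_ic_1\to0$, so $\beta=-\la\alpha\neq0$.

Thus $\xi$ agrees with the function $\xi$ of $g_{\alpha,\beta}$, up to a constant and $O(\rho^{-1})$. The horizontal distribution has negligible curvature, so we can choose angle coordinates in which its connection form is negligible. By Lemma~\ref{pert}, Theorem~\ref{main}(ii) holds with $\delta=1$.

\subsection{The case $k=1$}
Let $K$ be the generator of period $2\pi$. The rescaled data $(h,z,W)$ on $E/S^1$ converge to those of $M_\la$. Hence $W=s^{o(1)}$, $\ell=s^{1+o(1)}$ and $|z|\le C\ell$. Below, errors are measured relative to $h$, and $\delta>0$ may decrease from line to line.

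We first construct an approximate version of $\p_\tau$. For small $\ep>0$ let $\Omega_\pm=\{\pm z>-\ep\ell\}$. The flow of $\p_z$ distorts the conformal structures of the level sets at a negligible rate. Along an upward flow line from $\Omega_+$, the function $\ell$ is at least a constant times the sum of its initial value and the time. Letting $z\to+\infty$, we get a flow-invariant conformal structure on the level sets in $\Omega_+$, negligibly different from the given one.

Fix a large $c$. Comparison with $M_\la$ on each annulus shows that $\{z=c\}$ is a plane with quadratic area growth and with at most one cone point. Let $\zeta_+$ be a conformal coordinate on it, centered at the cone point if there is one. Extend it to $\Omega_+$ along the flow, and define $\zeta_-$ on $\Omega_-$ in the same way. As in Step 2 of Proposition~\ref{toda}, the normalized $\zeta_\pm$ converge to $\zeta$ in every blow-down.

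On $\Omega_+\cap\Omega_-$ we have $\log|\zeta_\pm|\approx\log s$. The map $\zeta_+\mapsto\zeta_-$ is a diffeomorphism between neighborhoods of infinity with negligible Beltrami coefficient. So $\zeta_-=a\zeta_++O(1)$ with $a\neq0$, and the fields $\p_\tau$ defined by $\zeta_+$ and $\zeta_-$ agree up to a relative error $O(s^{-\delta})$. Patching them, we get a field $\p_\tau$ with
\[
\p_\tau z=0,\qquad\mathcal L_{\p_\tau}h=A(h-dz^2)+O(s^{-\delta}),
\]
where $A$ solves the monopole equation up to a scale-invariant error $O(s^{-\delta})$. The functions $B$ and $W$ solve it up to negligible errors. By~\eqref{prop}, $B$ is bounded below near infinity and $A/B\to1/\gamma$.

\begin{lemma}
The functions $A/B$ and $W/B$ converge at infinity at a rate $O(s^{-\delta})$.
\end{lemma}
\begin{proof}
Let $f$ be one of them. It solves an elliptic equation with no term of order zero, up to an error $O(s^{-\delta_0})$. Its oscillation $o_t$ on $\{t\le s\le 2t\}$ is at most $t^{o(1)}$. It suffices to show that $t^\delta o_t$ is bounded for some small $\delta<\delta_0$.

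Suppose it is not. For large $T$, choose $t$ to maximize $o_t\min(t^\delta,T^{2\delta}t^{-\delta})$. As $T\to\infty$ we have $t\to\infty$ and $t^\delta o_t\to\infty$. Also $o_{bt}\le o_t\max(b,1/b)^\delta$. Subtract a constant from $f$, divide by $o_t$ and pass to a blow-down. We get a non-constant solution $f_\infty$ on the quotient of $M_\la$, with $|f_\infty|\le C\max(\rho,1/\rho)^\delta$.

By~\eqref{ward}, \eqref{tn} and~\eqref{prop}, the function $1/(\rho V_\la)$ solves the same equation. Using it as a barrier at the tip, we see that $f_\infty$ satisfies the maximum principle on $\{\rho\le R\}$. Harnack's inequality on $\{\rho=R\}$ then shows that its oscillation on $\{\rho\le R\}$ is at most $\vartheta$ times its oscillation on $\{\rho\le2R\}$. Here $\vartheta<1$ depends only on $M_\la$. If $2^\delta\vartheta<1$, then $f_\infty$ is constant, a contradiction.
\end{proof}

The limit of $W/B$ is positive, because $W=s^{o(1)}$. The field $X=z\p_z+\gamma\p_\tau$ satisfies $Xz=z$ and
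\[
\mathcal L_Xh=2h+(\gamma A-B)(h-dz^2)+O(s^{-\delta})=2h+O(s^{-\delta}).
\]
The function $(z^2+|\p_\tau|_h^2)^{1/2}$ is comparable to $\ell$, and its logarithmic derivative along $X$ tends to $1$. So the flow $\Psi_t$ of $X$ identifies a neighborhood of infinity with $\Sigma\times[0,\infty)$. The metrics $e^{-2t}\Psi_t^*h$ converge exponentially fast, with all derivatives. Their limit is a blow-down, hence the quotient of $M_\la$. The function $B$ is determined by $h$ and $z$, so it converges at the same rate. We have obtained an orbifold diffeomorphism under which $(h,z,W)$ agree up to $O(\rho^{-\delta})$ with the data of $M_\la$, where $W$ is multiplied by a positive constant.

By~\eqref{ward} and~\eqref{tn}, the quotient of $g_{\alpha,-\la\alpha}$ by the circle generated by $p\p_{\theta_1}-q\p_{\theta_2}$ has the same form, and the constant is proportional to $|\alpha|$. Its Euler number is $\pm1/pq$, and changes sign with $\alpha$. We choose $\alpha$ to match both the constant and the Euler number of $E$. The two circle bundles are then isomorphic. Their curvature forms differ by an exact form which is $O(\rho^{-1-\delta})$. For $\delta<1$, radial integration gives a primitive which is $O(\rho^{-\delta})$. After a gauge transformation the connection forms differ by $O(\rho^{-\delta})$, and so do the metrics and the K\"ahler forms. This finishes the proof of Theorem~\ref{main}.

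\section{Scalar-flat K\"ahler metrics on $\R^4$}\label{sec:R4}

In this section we prove Theorem~\ref{R4}(a). Since $\R^4$ is simply connected at infinity, a regular end of it is simply connected, and Theorem~\ref{main} applies. The Ricci form is exact on all of $\R^4$. By Stokes' theorem,
\[
\int|\Ric|^2=2\int|\psi|^2=-2\cs_\infty .
\]
If the end is ALE, then $\cs_\infty=0$. The metric is then Ricci-flat and asymptotically Euclidean, so it is flat by the Bishop-Gromov inequality. Otherwise~\eqref{csla}, with $\la=-\beta/\alpha$, gives the formula in the theorem. If $\alpha+\beta=0$, the metric is hyperk\"ahler, with finite energy and cubic volume growth. By~\cite{sz,m} it is a multi Taub-NUT metric, and since $b_2=0$ it is Taub-NUT.

\section{Examples}\label{sec:ex}

We now prove Theorem~\ref{R4}(b). Fix $\alpha>0>\beta$ with $\kappa=\alpha+\beta\neq0$. We reduce $g_{\alpha,\beta}$ by a circle whose generator is unbounded, and move the pole of the monopole, in the manner of the Gibbons-Hawking and LeBrun~\cite{l1} constructions.

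\subsection{An entire solution of the Toda equation}
Take $K=\p_{\theta_1}-\p_{\theta_2}$ and $L=\p_{\theta_2}$. Then $\eta=\xi_1$ and $\sigma=\log r+\kappa H$. Let $(H,r,\varphi)$ be cylindrical coordinates on $\R^3$, and put $D=1+\kappa^2r^2$. By~\eqref{ward},
\[
z=H-\tfrac12\kappa r^2,\quad \zeta=re^{\kappa H+i\varphi},\quad u=-2\kappa H,\quad h=D(dH^2+dr^2)+r^2d\varphi^2 .
\]
The pair $(\zeta,z)$ is a global coordinate system on $\R^3$, and $u_z=-2\kappa/D$. A function $W=V/D$ is a monopole iff
\begin{equation}\label{Veq}
\Delta V+\kappa^2V_{\varphi\varphi}-\frac{2\kappa}D\,(V_H+\kappa rV_r)=0,
\end{equation}
where $\Delta$ is the Euclidean Laplacian. The monopole of $g_{\alpha,\beta}$ is $W_0=V_{\alpha,\beta}/D$. It satisfies $\mathcal MW_0=-2\pi\delta_0$.

\subsection{Moving the pole}
Let $P$ be a point off the axis. We solve $\mathcal MW=-2\pi\delta_P$. Cut off $W_0$ near the origin and add a local fundamental solution, cut off near $P$. It remains to solve $\mathcal MW'=f$, where $f$ is smooth, has compact support and has integral zero in the coordinates $(\zeta,z)$. Split $f=\bar f+f^\perp$ by averaging in $\varphi$.

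The radial function $\int\bar f\,dz$ has integral zero on $\C$, so it is the Laplacian of a compactly supported radial function $f_1$. Let $\chi(z)$ be a bump function with integral one. Then $\bar f-\mathcal M(\chi f_1)=\p_zf_2$, where $f_2$ is axisymmetric and has compact support. For axisymmetric $\eta'$ we have
\[
\mathcal M(\p_z\eta')=\p_z(e^uD^{-1}\Delta\eta').
\]
Let $\eta'=O(\rho^{-1})$ solve $\Delta\eta'=De^{-u}f_2$. Then $\chi f_1+\p_z\eta'$ solves the equation for $\bar f$. Outside a compact set, adding it to $W_0$ amounts to replacing $\eta$ by $\eta+\eta'$ in~\eqref{joyce}.

For $f^\perp$ we use~\eqref{Veq} on functions $V$ with mean zero in $\varphi$. The vector field in its first order term is bounded and has divergence $4\kappa^2/D^2\le1/r^2$. So the associated quadratic form is at least
\[
\int\Bigl(|\nabla V|^2+\kappa^2V_\varphi^2-\frac{V^2}{2r^2}\Bigr)\geq\int\Bigl(\tfrac12|\nabla V|^2+\kappa^2V_\varphi^2\Bigr)\geq\kappa^2\int V^2.
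\]
The Lax-Milgram lemma gives a solution. The inequality persists, with smaller constants, after inserting a weight $e^{\ep\rho}$. Together with local elliptic estimates, whose constants grow polynomially, this shows that the solution and all its derivatives decay exponentially.

The resulting function $V=DW$ solves~\eqref{Veq} on $\R^3\setminus\{P\}$. It tends to $+\infty$ at $P$ and equals $V_{\alpha,\beta}+O(\rho^{-1})$ at infinity. By the maximum principle it is positive.

\subsection{The metrics}
The form $F_W$ is the curvature of a connection $\theta$ on the Hopf bundle over $\R^3\setminus\{P\}$. So $g=Wh+W^{-1}\theta^2$ is a scalar-flat K\"ahler metric on $\R^4\setminus\{0\}$. Near $P$, with $d_P$ the $h$-distance to $P$, we have $W=1/(2d_P)+O(1)$ with scale-invariant bounds on the derivatives. In Hopf coordinates $y\in\R^4$, the metric $g$ differs from the Euclidean one by $O(|y|^2)$, and it extends in $C^{1,1}$. By elliptic regularity it is smooth in harmonic coordinates.

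At infinity, the axisymmetric part of $W$ gives a metric $g_{\alpha,\beta}+O(\rho^{-1})$, by Lemma~\ref{pert}. The other part changes $W$ and $\theta$ by exponentially small terms. So $g$ is complete and asymptotic to $g_{\alpha,\beta}$.

The metric is not Ricci-flat, so its Killing fields are holomorphic. Its curvature decays and is not zero, so its isometry group is compact. A Killing field which commutes with $K$ vanishes at the unique zero of $K$. It descends to a field on $\R^3$ which vanishes at $P$ and preserves $h$ and $z$. It then preserves $u_z=-2\kappa/D$, hence $r$ and $H$, and so it is a constant multiple of $\p_\varphi$. Since $P$ is off the axis, this multiple is zero. The circle generated by $K$ is therefore a maximal torus, and $g$ is not toric.

Maximal tori are conjugate, so the number
\[
\frac{\sup|u_z|}{|u_z(P)|}=1+\kappa^2r(P)^2
\]
depends only on the homothety class of $g$. Different values of $r(P)>0$ therefore give non-homothetic metrics. This finishes the proof of Theorem~\ref{R4}.

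\end{document}
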